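\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\nat}{\natural}
\newcommand{\eq}{\mathrm{eq}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\HF}{HF}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title{Perfect Hamiltonians and the Hofer--Zehnder Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, on any closed symplectic manifold, one homologically
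essential (e.g., non-degenerate) periodic point which is not fixed
forces a Hamiltonian diffeomorphism to have infinitely many periodic
points. The same is true for an essential non-contractible orbit, under
a condition on its homotopy class which is automatic when the
fundamental group is residually finite. These are two forms of the
Hofer--Zehnder conjecture, and neither involves any assumption on the
quantum homology. We also show that the rotation numbers of a strongly
non-degenerate Hamiltonian diffeomorphism with finitely many periodic
points cancel in pairs, as the weights of a circle action do.

The forcing results come from a bound, uniform in $k$, on the extent to
which a Hamiltonian diffeomorphism can act non-trivially on the filtered
Floer complex of its $k$th iteration. The cancellation is read off from
the determinant of the equivariant pair-of-pants product.
\end{abstract}

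\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Introduction}
We show that a Hamiltonian diffeomorphism with finitely many periodic
points, on an arbitrary closed symplectic manifold, shares three basic
features with a generic element of a Hamiltonian torus action. Its
essential periodic points are fixed. Their orbits are contractible, up
to a mild group-theoretic caveat. Finally, in the non-degenerate case,
its rotation numbers come in opposite pairs. Read in the other
direction, each of these statements is a criterion for the existence of
infinitely many periodic orbits.

The background is as follows. The Conley conjecture predicts that on
most closed symplectic manifolds all Hamiltonian diffeomorphisms have
infinitely many periodic orbits. Ginzburg and G\"urel proved it for
manifolds without a spherical class of positive area and positive Chern
number, \cite{GG:rev}. It fails for toric manifolds and coadjoint
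orbits, and its substitute there is the conjecture of Hofer and Zehnder,
\cite[p.\ 263]{HZ}, modeled on Franks' theorem, \cite{Fr}. In the broad
reading of \cite{GG:survey}, this conjecture says that any orbit which
is not required by Floer theory forces infinitely many others. An orbit
can be superfluous because it has minimal period greater than one,
because it is not contractible, or because there are more contractible
fixed points than the Arnold conjecture calls for.

The first possibility is the question whether finiteness implies
perfectness. Following \cite{GG:rev}, a Hamiltonian is \emph{perfect} if
it has finitely many simple periodic orbits and all of them are
one-periodic. It is pointed out in \cite[Sect.\ 5]{GG:rev}, and again in
\cite{CGG:gen}, that the second condition holds in every known example
satisfying the first. To the best of our knowledge, this has been
explained only as a by-product of the Conley conjecture or of the
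fixed-point count. The count was established by Shelukhin for monotone
manifolds with semisimple quantum homology, \cite{Sh}, and then for
semipositive manifolds with the same property, \cite{AL}, and for toric
manifolds, \cite{BX:toric}. Manifolds such as $S^2\times K3$ are out of
reach of these results. Here we settle the question for essential orbits
on all closed manifolds.

The second possibility has been studied in \cite{Gu,GG:nc,Or,Su}. The
most general result so far, due to Bai, Shelukhin, Wilkins and Xu,
\cite{BSWX}, applies to all closed manifolds and to orbits whose class
in $H_1(M;\Z)$ has infinite order. We cover torsion classes and
null-homologous classes as well. In particular, we obtain the full
statement whenever $\pi_1(M)$ is finite, linear or, more generally,
residually finite.

We do not prove the conjecture in its third form: the bound on the
number of contractible fixed points remains open in general. However, we
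find a constraint which these points must satisfy on every manifold. It
is classical that the weights of a circle action with isolated fixed
points are symmetric with respect to zero; see, e.g., \cite{Ha}. For
Hamiltonian diffeomorphisms with finitely many periodic points,
relations of this type were known for $S^2$ and for certain
pseudo-rotations of projective spaces; see \cite{CKRTZ,GG:rot}. We prove
the symmetry for all strongly non-degenerate maps of this kind, without
assuming that the map is a pseudo-rotation.

The method relies on Shelukhin's theorem that bars in the Floer barcode
grow under iteration when no new orbits appear, \cite{Sh}; see also
\cite{CGG:HZ}. In those papers the growth is played against an upper
bound on all bars, and this is where the quantum homology enters. We use
no such bound. Instead, we consider the $\Z/k$-action on the Floer
complex of $\varphi^k$, which Polterovich and Shelukhin brought into
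Hofer geometry in \cite{PS}, and show that this action is trivial up to
an error independent of $k$. Hence it is trivial on long bars. The idea
of comparing nearby iterations, which we also use, goes back to
\cite{Gu}.

\subsection{Main results}
Let $\varphi=\varphi_H$ be a Hamiltonian diffeomorphism of a closed
symplectic manifold $M$. An isolated fixed point of $\varphi^k$ is
\emph{essential} if its local Floer homology over $\Q$ is non-zero. For
instance, this is so when the point is non-degenerate or, more
generally, has non-zero fixed point index. When $\Fix(\varphi^k)$ is
finite, $N(\varphi^k)$ stands for the total dimension of the rational
local Floer homology of its points. Conventions and the Floer-theoretic
input are collected in Section \ref{sec:prelim}; see, in particular,
Remark \ref{rmk:found} for the foundations.

\begin{Theorem}[Non-fixed orbits]
\label{thm:main}
Assume that $\Fix(\varphi^m)$ is finite and contains an essential point
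which is not fixed by $\varphi$. Then, for every sufficiently large
prime $p$, the map $\varphi$ has a periodic point whose minimal period
divides $mp$ and is divisible by $p$.
\end{Theorem}

By the prime number theorem, the number of periodic points of period up
to $k$ then grows at least as a constant times $k^2/\log k$.

\begin{Corollary}[Perfectness]
\label{cor:perfect}
Assume that $\varphi$ has finitely many periodic points. Then, for every
$k$, all essential points of $\Fix(\varphi^k)$ are fixed by $\varphi$,
and $N(\varphi^k)=N(\varphi)$.
\end{Corollary}

Thus a strongly non-degenerate Hamiltonian with finitely many simple
periodic orbits is perfect. Furthermore, a strongly non-degenerate map
with exactly $\dim H_*(M;\Q)$ fixed points either is a pseudo-rotation
or has infinitely many periodic points.

\begin{Theorem}[Non-contractible orbits]
\label{thm:nc}
Assume that $H$ has an essential one-periodic orbit representing an
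element $\alpha\neq 1$ of $\pi_1(M)$, and that one of the following
conditions holds:
\begin{itemize}
\item[(i)] $\alpha$ has non-trivial image in some finite quotient of
  $\pi_1(M)$;
\item[(ii)] $\alpha$ has finite order;
\item[(iii)] no two distinct positive powers of $\alpha$ are conjugate.
\end{itemize}
Then $H$ has infinitely many simple non-contractible periodic orbits. In
case {\rm (i)}, if the number of non-contractible one-periodic orbits is
finite, there is such an orbit of period $p$ for every sufficiently
large prime $p$.
\end{Theorem}

Condition (i) holds when $\alpha\neq 0$ in $H_1(M;\Z)$, and for all
$\alpha\neq 1$ when $\pi_1(M)$ is residually finite. The only classes
left out by the theorem have infinite order, die in all finite
quotients, and have two conjugate powers. Case (iii) is a variant of the
argument in \cite{Su,BSWX}, and the new cases are (i) and (ii).

These results are proved in Section \ref{sec:pf}. The key to Theorem
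\ref{thm:main} and to case (i) is the rotation bound, Theorem
\ref{thm:rot}, which is the subject of Section \ref{sec:rot}.

In Section \ref{sec:krein} we turn to the linearizations at the fixed
points. For $y\in\Fix(\varphi)$ and a unit complex number
$\lambda\neq\pm1$, let $\sgn_y(\lambda)$ be the \emph{Krein signature}
of $\lambda$, i.e., the signature of the Hermitian form
$-i\omega(v,\bar v)$ on the generalized $\lambda$-eigenspace of
$d\varphi_y$. It is zero when $\lambda$ is not an eigenvalue.

\begin{Theorem}[Cancellation of rotation numbers]
\label{thm:krein}
Assume that $\varphi$ is strongly non-degenerate and has finitely many
periodic points. Then
\begin{equation}
\label{eq:krein}
\sum_{y\in\Fix(\varphi)}\sgn_y(\lambda)=0
\end{equation}
for every unit complex number $\lambda\neq\pm1$. Moreover, at every
fixed point the number of eigenvalues in $(-1,0)$ is even.
\end{Theorem}

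For example, suppose that a strongly non-degenerate map has a simple
eigenvalue on the unit circle at one fixed point, and that this
eigenvalue does not occur at any other fixed point. Then the map has
infinitely many periodic points. In contrast with the Birkhoff--Lewis
theorem, no twist condition is needed.

\section{Preliminaries}
\label{sec:prelim}
In this section we fix notation and state the facts from Floer theory
used in the proofs. None of this material is new.

\subsection{Conventions and notation}
The manifold $(M^{2n},\omega)$ is closed and connected, and
$H\colon S^1\times M\to\R$, where $S^1=\R/\Z$. We regard the iteration
$H^{\nat k}(t,x)=kH(kt,x)$ as a one-periodic Hamiltonian and identify
its one-periodic orbits with the points of $\Fix(\varphi^k)$. Unlike in
\cite{GG:rev}, orbits are not assumed to be contractible. The map
$\varphi$ is \emph{strongly non-degenerate} if all fixed points of all
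its iterations are non-degenerate. The Conley--Zehnder index $\mu$ is
normalized to be $n$ at a non-degenerate maximum with small Hessian.

For an isolated point $y\in\Fix(\varphi^k)$, we denote its local Floer
homology over a field $\F$ by $\HF(\varphi^k,y;\F)$. It is the homology
of a finitely generated complex defined over $\Z$. Hence its dimension
over $\F_p$ is at least the dimension over $\Q$, with equality for large
$p$. An integer $l\geq1$ is \emph{admissible} for $y$ if no eigenvalue
of $d\varphi^k_y$ other than $1$ is an $l$th root of unity. In this
case, by \cite[Thm.\ 1.1]{GG:gap} (see also \cite{Sh}), $y$ is isolated
in $\Fix(\varphi^{kl})$ and
\begin{equation}
\label{eq:pers}
\dim\HF(\varphi^{kl},y;\F)=\dim\HF(\varphi^k,y;\F).
\end{equation}
All large primes are admissible.

We will need to single out orbits by their topological type. A
\emph{sector} $\fa$ is one of the following:
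\begin{itemize}
\item[(a)] A set of free homotopy classes of loops in $M$. Then
  $\Fix(\varphi^k,\fa)$ consists of the fixed points of $\varphi^k$
  whose orbits lie in these classes.
\item[(b)] A finite regular covering $M'\to M$ together with a deck
  transformation $g$. Then $\varphi$ also denotes the time-one map of
  the pull-back of $H$ to $M'$, which commutes with all deck
  transformations, and
  $\Fix(\varphi^k,\fa)=\{z\in M'\mid\varphi^k(z)=gz\}$.
\end{itemize}
In both cases $\varphi$ permutes the set $\Fix(\varphi^k,\fa)$. Floer
theory in a sector of type (b) involves no new moduli spaces: one counts
the lifts to $M'$ of the usual curves in $M$. When no sector is
indicated, all free homotopy classes are included.

\subsection{Floer complexes over the Novikov ring}
For a ring $A$, let $R(A)$ be the ring of series
$\sum a_iT^{\lambda_i}$ with $a_i\in A$, $\lambda_i\geq0$ and
$\lambda_i\to\infty$. Let $\fm$ be the ideal of series with only
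positive exponents. We set $R=R(\F)$ and write $\simeq$ for chain
homotopy over these rings.

\smallskip
\noindent{\bf (F1) Continuation.}
The Floer complex $C(K,\fa)$ of a Hamiltonian $K$ is the free $R$-module
generated by the one-periodic orbits in $\fa$ of a small non-degenerate
perturbation of $K$. In the differential, a trajectory of energy $E$ is
counted with weight $\pm T^E$.

A Hamiltonian connection on $\R\times S^1$ is a one-form with values in
$C^\infty(M)$. Suppose that it equals $K\,dt$ and $K'\,dt$ near the two
ends, and that the integral over the cylinder of the $C^0(M)$-norm of
its curvature is less than $c$. Counting solutions of the Floer
equation, weighted by $T$ to the power $c$ plus the topological energy,
gives a chain map $C(K,\fa)\to C(K',\fa)$. Concatenation of connections
corresponds to composition of maps. A path of connections with the same
ends and the same curvature bound gives a chain homotopy. In particular,
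if $\int\max_M|K_t-K'_t|\,dt<c$, the linear interpolation yields maps
$\kappa$ and $\kappa'$, going in opposite directions, with
$$
\kappa'\kappa\simeq T^{2c}\,\id .
$$

\smallskip
\noindent{\bf (F2) Isolated fixed points.}
Assume that $\Fix(\varphi^k,\fa)$ is finite. For a small perturbation,
every Floer trajectory either stays near one of the unperturbed orbits
or has energy bounded from below by a fixed positive constant. Let us
measure energy using the unperturbed actions and cancel the local part
of the differential. The result is Shelukhin's canonical complex
\begin{equation}
\label{eq:V}
V_k(\fa)=\bigoplus_{y\in\Fix(\varphi^k,\fa)}\HF(\varphi^k,y;\F)\otimes R;
\end{equation}
see \cite{Sh,AL} and \cite[Sect.\ 3]{BSWX}. It splits according to free
homotopy classes and can be used in place of $C(H^{\nat k},\fa)$ in
(F1). Its differential $\partial$ is divisible by $T^\epsilon$, where
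$\epsilon>0$ depends on $H$, $k$ and $\fa$, but not on $\F$. For flat
connections one can take $c=0$, and modulo $\fm$ the induced map counts
only the curves near flat sections.

The length of the shortest bar is
$$
\beta(k,\fa)=\sup\{\,t\mid\partial\equiv0\bmod T^t\,\}\in[\epsilon,\infty].
$$
We will repeatedly use the fact that homotopic maps between such
complexes are \emph{equal} modulo $T^t$ once both differentials vanish
modulo $T^t$.

\subsection{The equivariant pair-of-pants product}
Let $p$ be a prime and $\F=\F_p$. Let $\fa$ and $\fa'$ be two sectors of
type (a), or sectors of type (b) corresponding to $g$ and $g^p$. Assume
that
\begin{equation}
\label{eq:nonew}
\Fix(\varphi^{pk},\fa')=\Fix(\varphi^k,\fa)
\ \text{ and this set is finite.}
\end{equation}

\smallskip
\noindent{\bf (F3) Localization.}
The $\Z/p$-equivariant Floer complex $V^\eq_{pk}$ is a free complex over
$R(\F[[u]])$ whose underlying module consists of two copies of
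$V_{pk}(\fa')$ with scalars extended. Modulo $u$, its differential is
block-triangular with diagonal blocks $\pm\partial$. The equivariant
pair-of-pants product $P$ is a homotopy equivalence, over $R(\F((u)))$,
from the Tate complex of $V_k(\fa)^{\otimes p}$ to
$V^\eq_{pk}\otimes R(\F((u)))$. This Tate complex is homotopy equivalent
to a free complex of rank $2\rk V_k(\fa)$ whose differential is
divisible by $T^{p\beta(k,\fa)}$.

The product is due to Seidel for $p=2$, \cite{Se}, and to Shelukhin and
Zhao in general, \cite{SZ}. The statement over the Novikov ring is from
\cite{Sh}; see also \cite{AL,Su,BSWX}. The equivalence is proved by
reducing $P$ modulo $\fm$, where it becomes the sum of the local
isomorphisms of \cite{SZ} over the points of \eqref{eq:nonew}. Therefore
it holds in each sector. The following consequence is contained in the
arguments of \cite{Sh}; cf.\ \cite{CGG:HZ}.

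\begin{Lemma}[Growth of bars]
\label{lem:growth}
Assume \eqref{eq:nonew} and that $p$ is admissible for all points of
this set. Then the differential of $V^\eq_{pk}$ is divisible by
$T^{p\beta(k,\fa)}$, and
$$
\beta(pk,\fa')\geq p\,\beta(k,\fa).
$$
\end{Lemma}

\begin{proof}
Let $W$ be the last complex mentioned in (F3). By \eqref{eq:pers}, the
homotopy equivalent free complexes $W$ and
$V^\eq_{pk}\otimes R(\F((u)))$ have the same rank. The differential of
$W$ vanishes modulo $\fm$, so the equivalence is injective modulo $\fm$.
Hence it is an isomorphism. This proves the first assertion, and the
second follows by setting $u=0$.
\end{proof}

The last property will be used only in Section \ref{sec:krein}.

\smallskip
\noindent{\bf (F4) The case $p=2$.}
Here $u=h^2$, and $V^\eq_{2k}$ is the module $V_{2k}$ with scalars
extended to $R(\F_2[[h]])$. When $y^k$ and $y^{2k}$ are non-degenerate,
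Seidel's local calculation (see \cite{Se} and also \cite{CGG:HZ}) gives
\begin{equation}
\label{eq:local}
P(y^k\otimes y^k)\equiv h^{\mu(y^{2k})-2\mu(y^k)+n}\,y^{2k}\bmod\fm .
\end{equation}
Furthermore, $P$ is natural with respect to continuation. Namely,
doubling the data that define $\kappa$ and $\kappa'$ in (F1) gives maps
$\kappa^\eq$ and $\kappa'^{\,\eq}$ of equivariant complexes, defined
over $R(\F_2[[h]])$, such that
\begin{equation}
\label{eq:natural}
P\circ(\kappa\otimes\kappa)\simeq\kappa^\eq\circ P
\quad\text{and}\quad
\kappa'^{\,\eq}\kappa^\eq\simeq T^{4c}\,\id .
\end{equation}

\begin{Remark}
\label{rmk:found}
When $M$ is weakly monotone, (F1)--(F4) rest on classical
transversality; see \cite{AL,Su} for the equivariant part. For a general
closed manifold we rely on the integral Floer theory of Bai and Xu,
\cite{BX}, as presented and applied in \cite{BSWX}. A reader who prefers
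to avoid virtual techniques may assume throughout that $M$ is weakly
monotone. Beyond these properties, the only Floer-theoretic input is the
sign rule for bad orbits, which is used in the last assertion of Theorem
\ref{thm:krein}.
\end{Remark}

\section{Loop rotation and long bars}
\label{sec:rot}
From now on, we set
$$
c=4\max|H|+1 .
$$

\subsection{The rotation bound}
For a smooth map $\tau\colon S^1\to S^1$ of degree $k\geq1$, let
$$
H^\tau(t,x)=\tau'(t)\,H(\tau(t),x).
$$
Thus $H^\tau=H^{\nat k}$ when $\tau(t)=kt$, and in general the orbits of
$H^\tau$ are reparametrizations of the orbits of $H^{\nat k}$.

A path $\tau_s$ of such maps, constant for large $|s|$, is a map
$\tau\colon\R\times S^1\to S^1$. It defines the connection
$H(\tau,\cdot)\,d\tau$. This connection is flat, being the pull-back of
a connection over a circle. Its flat sections are the maps
$x(\tilde\tau(s,t))$, where $x\colon\R\to M$ is a trajectory of $H$ and
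$\tilde\tau$ is a real-valued lift of $\tau$.

Assume that $\Fix(\varphi^k,\fa)$ is finite. By (F1) and (F2), the path
induces a homotopy equivalence between the complexes of its end points.
Up to homotopy, it depends only on the homotopy class of the path. We
use these equivalences to identify the complexes of all $H^\tau$ with
$V_k(\fa)$.

The space of maps of degree $k$ is homotopy equivalent to a circle. Its
fundamental group is generated by the loop $\tau_\sigma(t)=kt+\sigma$,
$\sigma\in[0,1]$. We denote the automorphism induced by this loop by
$$
\rho\colon V_k(\fa)\to V_k(\fa).
$$
This is the rotation of loops by $1/k$, cf.\ \cite{PS}. The flat
sections now connect $x(kt)$ to $x(kt+1)$. Therefore, in terms of the
decomposition \eqref{eq:V},
\begin{equation}
\label{eq:perm}
\rho\bmod\fm\ \text{ maps }\ \HF(\varphi^k,y;\F)\
\text{ isomorphically onto }\ \HF(\varphi^k,\varphi(y);\F).
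\end{equation}

It is well known that $\rho$ acts trivially on the total Floer homology.
The standard homotopy spreads the rotation over the entire orbit, and
its cost in action is of order $k$. The next theorem shows that this
loss can be avoided.

\begin{Theorem}[Rotation bound]
\label{thm:rot}
For every $k\geq1$, every field $\F$ and every sector $\fa$ such that
$\Fix(\varphi^k,\fa)$ is finite, we have
$$
T^{2c}\rho\simeq T^{2c}\,\id\quad\text{on }V_k(\fa).
$$
\end{Theorem}

\emph{Idea of the proof.} The Hamiltonian $H^{\nat k}$ is obtained from
$H^{\nat(k+1)}$ by deleting one period of $H$, and the two are a bounded
distance apart regardless of where the deletion is made. Moving the
place of deletion once around the circle brings us back to the same
Hamiltonian, but shifts its orbits by one period.

\begin{proof}
Choose a smooth function $b\colon\R\to\R$ such that $0\leq b'\leq1$,
$b(0)=0$, $b=1$ on $[2,k+1]$ and $b(v+k+1)=b(v)+1$. For
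$\sigma\in[0,1]$, set
$$
\tau_\sigma(t)=(k+1)t-b\big((k+1)(t-\sigma)\big).
$$
Then $\tau_\sigma(t+1)=\tau_\sigma(t)+k$, so $\tau_\sigma$ is a map of
degree $k$. As real-valued functions, $\tau_1=\tau_0+1$. Hence
$\tau_\sigma$ is a loop in the space of maps of degree $k$, freely
homotopic to the generating loop, and it induces $\rho$.

Outside the arc $[\sigma,\sigma+2/(k+1)]$ we have
$\tau_\sigma(t)=(k+1)t$ modulo $1$, and there
$H^{\tau_\sigma}=H^{\nat(k+1)}$. On this arc both Hamiltonians are
bounded in absolute value by $(k+1)\max|H|$. As a consequence,
\begin{equation}
\label{eq:close}
\int_{S^1}\max_M\big|H^{\tau_\sigma}-H^{\nat(k+1)}\big|\,dt
\leq4\max|H|<c
\end{equation}
for all $\sigma$. Let $\kappa\colon V_k(\fa)\to C(H^{\nat(k+1)},\fa)$ be
the continuation map given by the linear interpolation from $H^{\tau_0}$
to $H^{\nat(k+1)}$, and let $\kappa'$ be the map in the opposite
direction. No assumption on the fixed points of $\varphi^{k+1}$ is
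needed here.

For each $\sigma$, consider the connection $a_\sigma$ on the cylinder
made of two parts. The first is the flat connection given by the path
from $\tau_0$ to $\tau_\sigma$ along our loop. The second is the linear
interpolation from $H^{\tau_\sigma}$ to $H^{\nat(k+1)}$. All connections
$a_\sigma$ have the same ends, namely $H^{\tau_0}$ and $H^{\nat(k+1)}$.
Their curvature comes only from the second part, and its integral is
less than $c$ by \eqref{eq:close}. The connection $a_0$ induces $\kappa$
and the connection $a_1$ induces $\kappa\rho$. By (F1),
$\kappa\rho\simeq\kappa$, and hence
$$
T^{2c}\rho\simeq\kappa'\kappa\rho\simeq\kappa'\kappa\simeq T^{2c}\,\id .
\qedhere
$$
\end{proof}

\begin{Corollary}
\label{cor:rot}
If $\beta(k,\fa)>2c$, then $\rho\equiv\id\bmod\fm$. In particular,
$\varphi(y)=y$ for every $y\in\Fix(\varphi^k,\fa)$ with
$\HF(\varphi^k,y;\F)\neq0$.
\end{Corollary}

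\begin{proof}
By Theorem \ref{thm:rot}, $T^{2c}(\rho-\id)=\partial K+K\partial$ for
some $R$-linear map $K$. The right-hand side is divisible by a power of
$T$ greater than $2c$. Since $V_k(\fa)$ is free, all entries of
$\rho-\id$ lie in $\fm$. The second assertion follows from
\eqref{eq:perm}.
\end{proof}

\subsection{Nearby iterations}
Long bars survive the passage to nearby iterations. We record this
standard fact in the form we need.

\begin{Lemma}
\label{lem:near}
Let $k,l\geq1$ and $j=|k-l|$. Assume that $\Fix(\varphi^k,\fa)$ and
$\Fix(\varphi^l,\fa)$ are finite and $\beta(k,\fa)>2cj$. Then
$\rk V_l(\fa)\geq\rk V_k(\fa)$. If the ranks are equal, then
$\beta(l,\fa)\geq\beta(k,\fa)-2cj$.
\end{Lemma}

\begin{proof}
Composing the maps from the proof of Theorem \ref{thm:rot}, we obtain
chain maps $f\colon V_k(\fa)\to V_l(\fa)$ and
$f'\colon V_l(\fa)\to V_k(\fa)$ with $f'f\simeq T^{2cj}\id$. Since
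$\beta(k,\fa)>2cj$, we have $f'f=T^{2cj}U$, where $U\equiv\id\bmod\fm$
is invertible. Thus $f$ is injective. If the ranks are equal, $f$ is
invertible over the field of fractions and $T^{2cj}f^{-1}=U^{-1}f'$ has
entries in $R$. It remains to note that the differential of $V_l(\fa)$
is $f\partial f^{-1}$.
\end{proof}

\section{Proofs of the forcing theorems}
\label{sec:pf}
Theorem \ref{thm:main} and the first case of Theorem \ref{thm:nc} are
both consequences of the following result. For a sector $\fa$, set
$\fa_p=\fa$ if $\fa$ is the set of all classes or consists of the
trivial class alone. If $\fa$ is of type (b) and corresponds to $g$, let
$\fa_p$ be the sector corresponding to $g^p$. In each of these cases,
$\Fix(\varphi^k,\fa)\subset\Fix(\varphi^{pk},\fa_p)$.

\begin{Proposition}
\label{prop:key}
Let $\fa$ be as above. Assume that $\Fix(\varphi^k,\fa)$ is finite and
contains an essential point $y$ with $\varphi(y)\neq y$. Then
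$$
\Fix(\varphi^{pk},\fa_p)\neq\Fix(\varphi^k,\fa)
$$
for every sufficiently large prime $p$.
\end{Proposition}

\begin{proof}
Let $\epsilon$ be the constant from (F2) for $V_k(\fa)$; recall that it
does not depend on the field. Let $p>2c/\epsilon$ be a prime which is
admissible for all points of $\Fix(\varphi^k,\fa)$, and assume that the
two sets coincide. Over $\F_p$, Lemma \ref{lem:growth} gives
$$
\beta(pk,\fa_p)\geq p\epsilon>2c .
$$
Since $y$ is essential, $\HF(\varphi^{pk},y;\F_p)\neq0$ by
\eqref{eq:pers}. Then $\varphi(y)=y$ by Corollary \ref{cor:rot}, which
is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Proposition \ref{prop:key} with $k=m$ and the sector of all
classes. For every large prime $p$ we obtain a point fixed by
$\varphi^{mp}$ but not by $\varphi^m$. Its minimal period divides $mp$
and does not divide $m$, so it is divisible by $p$.
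\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:perfect}]
The first assertion is immediate from Theorem \ref{thm:main}. To prove
the second, let $q$ be a common multiple of the minimal periods of all
periodic points and of the orders of all roots of unity occurring as
eigenvalues of their linearized return maps. If $l$ is coprime to $q$,
then $\Fix(\varphi^{kl})=\Fix(\varphi^k)$ for every $k$, and $l$ is
admissible for all points of this set. By \eqref{eq:pers},
$\rk V_{kl}=\rk V_k$ over any field.

Fix $k$ and $k'$, and let $p$ be a large prime. Over $\F_p$ we have
$\rk V_k=N(\varphi^k)$ and $\rk V_{k'}=N(\varphi^{k'})$. By Lemma
\ref{lem:growth}, we can also ensure that $\beta(pk)>2ck'q$. Choose
$l\equiv1\bmod q$ with $|k'l-pk|\leq k'q$. By Lemma \ref{lem:near},
$$
N(\varphi^{k'})=\rk V_{k'l}\geq\rk V_{pk}=N(\varphi^k).
$$
Exchanging $k$ and $k'$, we obtain equality.
\end{proof}

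\begin{proof}[Proof of Theorem \ref{thm:nc}]
We can assume that there are finitely many non-contractible one-periodic
orbits, for otherwise there is nothing to prove.

\emph{Case (i).} Let $\Gamma$ be a finite quotient of $\pi_1(M)$ in
which $\alpha$ survives, and let $M'\to M$ be the corresponding regular
covering. The initial point of our orbit has a lift $z\in M'$ with
$\varphi(z)=gz$, where $1\neq g\in\Gamma$. Let $\fa$ be the sector
corresponding to $g$. The set $\Fix(\varphi,\fa)$ is finite because its
points lie over non-contractible orbits. The point $z$ is essential, and
$\varphi(z)\neq z$ because $\Gamma$ acts freely.

By Proposition \ref{prop:key}, for every large prime $p>|\Gamma|$ there
is a point $w\in M'$ such that
$$
\varphi^p(w)=g^pw\quad\text{and}\quad\varphi(w)\neq gw .
$$
Since $g^p\neq1$, the projection of $w$ to $M$ lies on a
non-contractible $p$-periodic orbit. Suppose that this projection is a
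fixed point. Then $\varphi(w)=g_1w$ for some $g_1\in\Gamma$, and
$g_1^p=g^p$. As $p$ is coprime to $|\Gamma|$, it follows that $g_1=g$,
which is impossible. Hence the orbit is simple.

\emph{Cases (ii) and (iii).} Arguing by contradiction, assume that there
are only finitely many simple non-contractible periodic orbits, with
periods $d_1,\ldots,d_s$ and classes $\alpha_1,\ldots,\alpha_s$. Every
non-contractible periodic orbit is an iteration of one of them. Let $q$
be a common multiple of all $d_i$ and of the products of $d_i$ with the
order of $\alpha_i$, whenever this order is finite.

Let $\fa$ be the set of all non-trivial classes. For a prime $p>q$ we
have $\Fix(\varphi^p,\fa)=\Fix(\varphi,\fa)$ and $\alpha^p\neq1$. By
Lemma \ref{lem:growth}, $\beta(p,\fa)>2c(q+s)$ over $\F_p$ when $p$ is
large. Let $\fb$ be the sector consisting of the class of $\alpha^p$
alone. By \eqref{eq:pers}, $V_p(\fb)$ is a non-zero direct summand of
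$V_p(\fa)$. By Lemma \ref{lem:near}, the set $\Fix(\varphi^k,\fb)$ is
non-empty whenever $p\leq k\leq p+q+s$. In other words, for each such
$k$ there is an index $i$ with
\begin{equation}
\label{eq:conj}
d_i\mid k\quad\text{and}\quad\alpha_i^{k/d_i}\sim\alpha^p,
\end{equation}
where $\sim$ denotes conjugacy.

In case (ii), take $k$ divisible by $q$. By \eqref{eq:conj}, $\alpha_i$
has finite order. Then $\alpha_i^{k/d_i}=1$ by the choice of $q$,
contradicting $\alpha^p\neq1$. In case (iii), pick two values $k\neq k'$
with the same index $i$. Then
$$
\alpha^{pk'/d_i}\sim\alpha_i^{kk'/d_i^2}\sim\alpha^{pk/d_i},
$$
contrary to the assumption.
\end{proof}

\begin{Remark}
One can also count only contractible orbits, as is done in
\cite{GG:rev}. Corollary \ref{cor:perfect} and Theorem \ref{thm:krein}
remain valid in that setting: it suffices to use the sector of the
trivial class throughout their proofs.
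\end{Remark}

\begin{Remark}
For monotone $M$, a uniform bound on the spectral norm of the iterations
would bound the lengths of all bars, by \cite{KS}, and would give the
full fixed-point count. A bound of this kind is stated in \cite[Thm.\
1.3]{GG:rev}, but we do not use it. In the first arXiv version of its
proof, the augmented action of a $k$th iteration is taken to be the
asymptotic spectral invariant rather than $k$ times this invariant. With
the factor $k$ restored, the argument does not appear to give the bound.
\end{Remark}

\section{Rotation numbers}
\label{sec:krein}
In this section we prove Theorem \ref{thm:krein}. Thus $\varphi$ is
strongly non-degenerate and has finitely many periodic points. By
Corollary \ref{cor:perfect}, all of them are fixed; let $r$ be their
number. No eigenvalue at a fixed point is a root of unity. Hence every
iteration is admissible, and for each $k$ the complex $V_k$ has the
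basis $y^k$, $y\in\Fix(\varphi)$.

\subsection{Negative eigenvalues}
Assume that $d\varphi_y$ has an odd number of eigenvalues in $(-1,0)$.
Then the even iterations of $y$ are bad orbits: the generator of the
loop rotation reverses their orientation lines; see, e.g., \cite{BM}.
Let $p$ be a large odd prime. Over $\F_p$ we have
$\rho(y^{2p})\equiv-y^{2p}\bmod\fm$. On the other hand, $\beta(2p)>2c$
by Lemma \ref{lem:growth}. This contradicts Corollary \ref{cor:rot} and
proves the last assertion of the theorem.

\subsection{Proof of the cancellation formula}
The proof of \eqref{eq:krein} takes three steps. We work over $\F_2$ and
set
$$
S(k)=\sum_{y\in\Fix(\varphi)}\big(\mu(y^{2k})-2\mu(y^k)\big).
$$
Here the trivialization along $y^{2k}$ is the double of the one along
$y^k$, so that $S(k)$ is independent of the choices. By
\eqref{eq:local}, $S(k)+rn$ is the $h$-adic order of the determinant of
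$P$ modulo $\fm$. The idea is to show that this order does not change
under continuation, and then to recover the rotation numbers from $S$ by
Fourier analysis.

\smallskip
\emph{Step 1: Long bars on long intervals.}
Set $G=4cr+1$. By Lemma \ref{lem:growth}, $\beta(2^i)\geq2^i\beta(1)$.
By Lemma \ref{lem:near}, there are intervals $I_i\subset\Z$ of positive
integers, with $|I_i|\to\infty$, such that $\beta(k)\geq G$ for all
$k\in I_i$.

\smallskip
\emph{Step 2: The function $S$ is constant on each $I_i$.}
Let $k$ and $k+1$ lie in $I_i$. Modulo $T^G$, the differentials of $V_k$
and $V_{k+1}$ vanish. By Lemma \ref{lem:growth}, so do the differentials
of $V^\eq_{2k}$ and $V^\eq_{2k+2}$.

It follows that the Tate homology of $(V_k\otimes V_k)/T^G$ is free over
$R(\F_2((h)))/T^G$ with basis $y^k\otimes y^k$. Hence $P$ is represented
in homology by an $r\times r$ matrix $P_k$, and by \eqref{eq:local},
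\begin{equation}
\label{eq:det}
\det P_k\equiv h^{S(k)+rn}\bmod\fm .
\end{equation}
The same holds for $k+1$.

Let $\kappa\colon V_k\to V_{k+1}$ and $\kappa'$ be the continuation maps
from the proof of Theorem \ref{thm:rot}. On Tate homology,
$\kappa\otimes\kappa$ acts by the matrix whose entries are the squares
of the entries of $\kappa$, because the off-diagonal terms are
boundaries. In characteristic two, the determinant of this matrix is
$(\det\kappa)^2$. Passing to determinants in (F1) and
\eqref{eq:natural}, we obtain the following relations modulo $T^G$:
\begin{gather}
\det\kappa'\cdot\det\kappa=T^{2cr},\qquad
\det\kappa'^{\,\eq}\cdot\det\kappa^\eq=T^{4cr},
\label{eq:inv}\\
\det P_{k+1}\cdot(\det\kappa)^2=\det\kappa^\eq\cdot\det P_k .
\label{eq:comm}
\end{gather}

Let us compare the terms of lowest order in $T$. By \eqref{eq:inv}, the
lowest term of $\det\kappa$ is $T^a$ with $a\leq2cr$. The lowest term of
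$\det\kappa^\eq$ is $f(h)\,T^{a'}$ with $a'\leq4cr$, where $f$ is a
power series in $h$. The crucial point is that $\kappa'^{\,\eq}$ is also
defined without inverting $h$. Thus \eqref{eq:inv} shows that $f$ is a
unit in $\F_2[[h]]$. Both $2a$ and $a'$ are less than $G$, and so
\eqref{eq:det} and \eqref{eq:comm} imply that
$$
h^{S(k+1)}=f(h)\,h^{S(k)} .
$$
Therefore $S(k+1)=S(k)$.

\smallskip
\emph{Step 3: Fourier analysis.}
For a fixed point $y$, list the eigenvalues of $d\varphi_y$ on the unit
circle as $e^{2\pi i\theta_j}$, repeating each one as many times as the
Krein form has positive squares on its generalized eigenspace. All
$\theta_j$ are irrational. Up to an overall change of sign of the Krein
form, which does not affect \eqref{eq:krein}, the index iteration
formula reads
$$
\mu(y^k)=k\,a_y+\sum_j\big(2\lfloor k\theta_j\rfloor+1\big)
$$
for some $a_y\in\Z$; see, e.g., \cite{Lo}. Let
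$\Theta\subset\R/\Z$ be the multiset formed by the numbers $\theta_j$
for all fixed points together. Then
$$
S(k)=\sum_{\theta\in\Theta}w(k\theta),
$$
where $w\colon\R/\Z\to\R$ equals $-1$ on $(0,1/2)$ and $1$ on $(1/2,1)$.
The Fourier coefficients of $w$ are $\hat w(m)=2i/(\pi m)$ for odd $m$
and $\hat w(m)=0$ for even $m$.

Denote by $\nu(\theta)$ the multiplicity of $\theta$ in $\Theta$ minus
the multiplicity of $-\theta$. This is exactly the left-hand side of
\eqref{eq:krein} for $\lambda=e^{2\pi i\theta}$, and we need to show
that $\nu=0$.

Fix an irrational $\eta\in\R/\Z$. For an irrational $\theta$, the points
$k\theta$ with $k\in I_i$ become equidistributed as $i\to\infty$.
Approximating $w$ in the mean by trigonometric polynomials, we see that
the average of $w(k\theta)e^{-2\pi ik\eta}$ over $k\in I_i$ converges to
$\hat w(m)$ if $\eta=m\theta$ for some (necessarily unique) $m\in\Z$,
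and to zero otherwise. On the other hand, $S$ is bounded and, by Step 2,
constant on $I_i$. Hence the average of $S(k)e^{-2\pi ik\eta}$ over
$I_i$ converges to zero. Summing over $\Theta$ and combining the terms
with $m$ and $-m$, we arrive at
\begin{equation}
\label{eq:fourier}
\sum_{m>0\text{ odd}}\ \frac1m\sum_{\theta:\ m\theta=\eta}\nu(\theta)=0 .
\end{equation}

Write $\theta\prec\eta$ if $\eta=m\theta$ for some integer $m>1$. On the
irrational points of $\R/\Z$ this relation is transitive and
irreflexive. If $\nu\neq0$, the finite support of $\nu$ has a minimal
element $\eta$. For this $\eta$, only the term with $m=1$ contributes to
\eqref{eq:fourier}, and hence $\nu(\eta)=0$. This contradiction
completes the proof of Theorem \ref{thm:krein}. \qed

\begin{Remark}
The determinant detects the rotation numbers but not the size of the
Floer complex, and loop rotation does not distinguish one good
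contractible fixed point from another. In particular, our arguments do
not rule out extra contractible fixed points whose rotation numbers
cancel among themselves. For strongly non-degenerate maps, and up to the
caveat in Theorem \ref{thm:nc}, this is what remains of the
Hofer--Zehnder conjecture.
\end{Remark}

\end{document}
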